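\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\numberwithin{lemma}{section}

\newcommand\R{{\mathbb{R}}}
\newcommand\E{{\mathbb{E}}}
\newcommand\one{{\mathbf{1}}}
\newcommand\SO{{\mathrm{SO}}}
\newcommand\VSP{{\mathrm{VSP}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Random unitaries and the vector-in-subspace problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the vector-in-subspace problem, Alice holds a unit vector in $\R^N$, Bob holds a subspace $H$ of dimension $N/2$, and they must decide whether the vector lies within distance $\vartheta$ of $H$ or of $H^\perp$. One message of $\lceil\log_2 N\rceil$ qubits suffices. Klartag and Regev \cite{KR11} proved that interactive classical protocols need $\Omega(N^{1/3})$ bits, and asked whether Raz's upper bound of $O(\sqrt N)$ \cite{Raz99} is tight. We show that the complexity is $\Theta(\sqrt N)$ for every fixed $0<\vartheta<1/\sqrt2$, and that it is $\Omega(\sqrt{N/\log N})$ even for $\vartheta=0$. The proof has three parts:
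\begin{enumerate}
\item We phrase the problem as a two-party analogue of the framework of Fefferman and Umans \cite{FU10}, in which an arbitrary unitary $U$ defines a quantumly recognizable correlation between two vectors. Here $U$ is random and only Bob knows it.
\item We prove that, on every rectangle of measure $\exp(-o(\sqrt N))$, the positively and negatively correlated distributions together carry nearly twice the uncorrelated mass, or more.
\item We show that the framework embeds in itself at every scale, which takes us from noisy correlations to exact ones.
\end{enumerate}
\end{abstract}

\section{Introduction}

A message of $q$ qubits is a unit vector in a space of dimension $N=2^q$, and a yes/no measurement of it is a subspace. How much classical communication does it take to predict the outcome, if the sender and the receiver may talk back and forth? The question is captured by the following problem, which is complete for one-way quantum communication \cite{Kre95}.

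\begin{definition}[\cite{Kre95,Raz99}]
Let $N$ be even and $0\le\vartheta<1/\sqrt2$. In the problem $\VSP_\vartheta$, Alice receives a unit vector $u\in\R^N$ and Bob receives a subspace $H\subseteq\R^N$ of dimension $N/2$. They are promised that $u$ is within distance $\vartheta$ of either $H$ or $H^\perp$, and must decide which, with error probability at most $1/3$.
\end{definition}

Quantumly, Alice sends $u$ and Bob measures it. This has no error when $\vartheta=0$, and a constant number of copies suffices for any fixed $\vartheta$. Classically, Raz \cite{Raz99} gave a one-way protocol with $O(\sqrt N)$ bits. Our main result is that interaction does not improve on it.

\begin{theorem}\label{thm:main}
Every randomized two-way protocol for $\VSP_\vartheta$ communicates $\Omega(\sqrt{N/\log N})$ bits. If $\vartheta>0$, it also communicates $\Omega(\sqrt{N/\log(1/\vartheta)})$ bits. In particular, for every fixed $0<\vartheta<1/\sqrt2$, the randomized communication complexity of $\VSP_\vartheta$ is $\Theta(\sqrt N)$.
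\end{theorem}

For $\vartheta=0$ this determines the exponent, but a factor $\sqrt{\log N}$ remains between the bounds.

We write our hard distribution in a form like that of Fefferman and Umans \cite{FU10}. Generalizing Aaronson's forrelation \cite{Aar10}, they observed that the Fourier transform can be replaced by other unitaries $U$: a quantum algorithm recognizes the pair $(x,\sgn(Ux))$ by measuring the overlap of the second vector with $Ux$. One may therefore choose $U$ to suit the classical lower bound. They chose a sparse $U$, aiming at constant-depth circuits. We choose $U$ at random and give it to Bob, while Alice gets the two vectors. Bob's subspace is then the graph of $U$.

\begin{definition}
For $c\in[-1,1]$, the distribution $D_c$ on triples $(x,z,U)$ in dimension $n$ is sampled as follows. Draw $U\in\SO(n)$ from the Haar measure. Independently, draw a uniformly random pair of unit vectors $x,y\in\R^n$ with $\ip xy=c$. Set $z=Uy$. Alice receives $(x,z)$ and Bob receives $U$. The {\em acceptance curve} of a protocol is the function
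\[p(c)=\Pr_{D_c}[\mbox{the protocol accepts}].\]
\end{definition}

The quantum test has acceptance curve $(1+c)/2$. Theorem \ref{thm:main} follows from three results, which show that classical curves are almost flat:
\begin{itemize}
\item For two particular distributions $P_+$ and $P_-$, with correlations near $2/3$ and $-2/3$, the mixture $(P_++P_-)/2$ gives every rectangle of product measure at least $e^{-k}$ a mass of at least $1-O(k^2/n)$ times that measure (Theorem \ref{thm:rectangle}). Most of the work is here.
\item The curve of a $k$-bit protocol has second differences $O(k^2/n)$ at every scale (Proposition \ref{prop:second} and Lemma \ref{lem:closure}).
\item Such a curve changes by $O(k/\sqrt n+Lk^2/n)$ between $c=0$ and $c=1-2^{-L}$ (Theorem \ref{thm:flat}).
\end{itemize}

\subsection{The vector-in-subspace question}

Raz \cite{Raz99} gave the first exponential separation between bounded-error quantum and classical communication, using a quantum protocol with two messages. Gavinsky, Kempe, Kerenidis, Raz and de Wolf \cite{GKKRW07} separated the one-way models, with a classical bound of $\Omega(\sqrt N)$. Their problem becomes easy once Bob may speak.

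Klartag and Regev \cite{KR11} showed that a single quantum message can beat classical interaction, by proving an $\Omega(N^{1/3})$ bound for $\VSP_0$. This is the best published two-way bound we know of, for any fixed $\vartheta$. They explained that the rectangle bound used in their proof cannot give more, and posed the gap as an open problem. They also suggested treating $H$ and $H^\perp$ together, in the spirit of the Gap-Hamming lower bound of Chakrabarti and Regev \cite{CR12}, and formulated a sampling conjecture for this purpose. Grupel \cite{Gru17} proved a special case of that conjecture, which gives $\Omega(\sqrt N)$ for a restricted class of protocols. For two-party versions of forrelation, Girish, Raz and Tal \cite{GRT21} proved a bound of $\widetilde\Omega(N^{1/4})$, and Girish, Sinha, Tal and Wu \cite{GSTW23} raised it to $\widetilde\Omega(N^{1/3})$.

The form of our rectangle inequality comes from \cite{CR12} and the suggestion in \cite{KR11}. The hypercontractive estimate in Section \ref{sec:harmonic} is of the kind used in \cite{GKKRW07,KR11}. Gaussian versions of forrelation appear in \cite{Aar10,RT19}, and the use of transportation inequalities to handle a large set goes back to Marton \cite{Mar86} and Talagrand \cite{Tal96}. The new parts are the argument of Section \ref{sec:rectangle} and the passage to exact correlations.

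\subsection{Techniques}

\paragraph{Showing that a large rectangle cannot avoid both correlations.}
Fix a rectangle $A\times B$ of measure $e^{-k}$. If $B$ is the whole group, a second moment calculation works up to $k\approx\sqrt n$: the probability of $A$ hardly depends on a typical $U$. The difficulty is that $B$ may consist entirely of atypical matrices.

We couple a random $U'\in B$ with a Haar-random $U$ at distance $O(\sqrt{k/n})$. Alice's input is a Gaussian signal that depends on Bob's matrix, plus Gaussian noise. We can therefore produce her input for $U'$ by using the signal for $U$, and changing the covariance of the {\em noise} by a small matrix $\Delta$. By Jensen's inequality, this multiplies the probability of $A$ by at least about $\exp(\pm\ip\Delta\Psi/2)$. The sign is that of the correlation, and $\Psi$ is a matrix of norm $O(k)$ that depends only on the signal.

The exponent can be as large as $k^{3/2}/\sqrt n$, so bounding it would only recover $n^{1/3}$. We make it cancel between the two signs instead. For that, it must have nearly the same distribution in both cases. It can be estimated from a noisy copy of $\Psi$ carrying only $O(k)$ bits of information, much as in the inner product protocol of Kremer, Nisan and Ron \cite{KNR99}. Since $U$ is now typical, the second moment calculation shows that this copy is nearly independent of $U$ under either sign.

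\paragraph{Showing that the noise can be removed.}
The argument above needs noise, and $D_1$ has none. However, a protocol in dimension $2n$ with curve $p(c)$ gives a protocol in dimension $n$ with curve $p(t+bc)$. The same inequality thus applies to every subinterval of $[-1,1]$. A hybrid argument along $c=1-2^{-i}$ then reaches $1-1/n$ in $O(\log n)$ steps. The last step, to $c=1$, is cheap because $p$ is close to a polynomial of degree $k$.

\section{A two-party framework}

\subsection{Preliminaries}

Let $S$ be the unit sphere in $\R^n$, where $n\ge3$. Let $\sigma$ be the uniform probability measure on $S\times S$, and $\mu$ the Haar probability measure on $\SO(n)$. Under each $D_c$, the pair $(x,z)$ has law $\sigma$. For matrices, $\ip MK=\Tr(M^TK)$, and $\|M\|_F$ is the corresponding norm. Implied constants are absolute unless stated otherwise.

Protocols use public coins and are measurable, as in \cite{KR11}. This includes protocols that first round their inputs to finite precision. The output is determined by the transcript and the coins. Thus, for fixed coins, a $k$-bit protocol partitions the inputs into at most $2^k$ measurable rectangles $A\times B$, with $A\subseteq S\times S$ and $B\subseteq\SO(n)$, and accepts some of them.

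We use four standard facts.

\begin{fact}[Hypercontractivity; see \cite{Jan97}]\label{fact:hyper}
If $Y$ is a polynomial of degree at most $d$ in independent standard Gaussians and $q\ge2$, then $\|Y\|_q\le(q-1)^{d/2}\|Y\|_2$.
\end{fact}

\begin{fact}[Spherical harmonics; see \cite{Vil68}]\label{fact:harm}
The space $L^2(S)$ is the orthogonal sum of the spaces ${\cal H}_j$ of homogeneous harmonic polynomials of degree $j\ge0$. These are pairwise inequivalent, absolutely irreducible representations of $\SO(n)$. Their dimensions $d_j$ increase with $j$, and $d_j\ge\binom{n+j-2}{j}\ge(n/2j)^j$ for $j\ge1$. For $Y\in{\cal H}_j$ and $y\in S$, the average of $Y$ over $\{x\in S:\ip xy=c\}$ is $G_j(c)Y(y)$. Here $G_j$ is a polynomial of degree $j$ with $G_j(1)=1$ and $|G_j|\le1$ on $[-1,1]$.
\end{fact}

\begin{fact}[Transportation]\label{fact:transport}
If $\mu(B)\ge e^{-k}$, there is a coupling of $U\sim\mu$ and $U'\sim\mu(\,\cdot\mid B)$ with $\E\|U'-U\|_F^2=O(k/n)$.
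\end{fact}

This follows from the logarithmic Sobolev inequality on $\SO(n)$, whose constant is $O(1/n)$ \cite[Chapter 5]{Mec19}, together with the theorem of Otto and Villani \cite{OV00} that such an inequality implies the quadratic transportation inequality.

\begin{fact}[Markov and Bernstein; see \cite{BE95}]\label{fact:markov}
If a real polynomial $Y$ of degree at most $k$ satisfies $|Y|\le M$ on $[-1,1]$, then $|Y'(c)|\le k^2M$ and $|Y'(c)|\le kM/\sqrt{1-c^2}$ for $|c|<1$.
\end{fact}

Applying the second inequality twice, the second time on $[-0.95,0.95]$, gives $|Y'|=O(kM)$ and $|Y''|=O(k^2M)$ on $[-0.9,0.9]$.

\subsection{Operations on acceptance curves}

\begin{lemma}\label{lem:closure}
Let $p$ be the acceptance curve of a $k$-bit protocol in dimension $2n$.
\begin{enumerate}
\item $p^2$ is the curve of a $2k$-bit protocol in dimension $2n$.
\item If $|t|+|b|\le1$, then $c\mapsto p(t+bc)$ is the curve of a $k$-bit protocol in dimension $n$.
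\end{enumerate}
\end{lemma}

\begin{proof}
Given any input $(x,z,U)$ in dimension $2n$, the players can draw public Haar-random $V,W\in\SO(2n)$ and run the protocol on $(Vx,Wz,WUV^T)$. The new matrix is Haar-random and independent of $V$, and its transpose maps $Wz$ to $VU^Tz$. So the new triple has law $D_c$ with $c=\ip z{Ux}$. We may therefore assume that {\em every} input is accepted with probability $p(\ip z{Ux})$. Running this protocol twice independently, and accepting if both runs accept, proves the first part.

For the second part, choose angles with $\cos(\alpha-\phi)=t+b$ and $\cos(\alpha+\phi)=t-b$. Then $\cos\alpha\cos\phi=t$ and $\sin\alpha\sin\phi=b$. On input $(x,z,U)$ in dimension $n$, the players form
\[\bar x=(x,0),\qquad \bar z=(\cos\alpha\cdot x,\ \sin\alpha\cdot z),\qquad
\bar U=\begin{pmatrix}\cos\phi\cdot I&-\sin\phi\cdot U^T\\ \sin\phi\cdot U&\cos\phi\cdot I\end{pmatrix}.\]
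The matrix $\bar U$ is orthogonal, and it has determinant $1$ by continuity in $\phi$. Finally, $\ip{\bar z}{\bar U\bar x}=t+b\ip z{Ux}$.
\end{proof}

\section{A large set of pairs says little about $U$}
\label{sec:harmonic}

For $h\in L^2(\sigma)$, let $h_j$ be its projection onto ${\cal H}_j\otimes{\cal H}_j$. Let $(T_ch)(U)$ be the expectation of $h(x,z)$ under $D_c$, conditioned on $U$. In particular, $(T_1h)(U)=\E_x\,h(x,Ux)$.

\begin{lemma}\label{lem:expand}
In $L^2(\mu)$ we have $T_ch=\sum_{j\ge0}G_j(c)\,T_1h_j$. The functions $T_1h_j$ are pairwise orthogonal, and $\|T_1h_j\|_2^2=\|h_j\|_2^2/d_j$.
\end{lemma}

\begin{proof}
The map $T_c$ is a conditional expectation, so it is a contraction from $L^2(\sigma)$ to $L^2(\mu)$. It therefore suffices to consider finite linear combinations of products $Y(x)\widetilde Y(z)$, where $Y\in{\cal H}_i$ and $\widetilde Y\in{\cal H}_j$ come from orthonormal bases. By Fact \ref{fact:harm}, $T_c$ maps such a product to $G_i(c)\ip Y{\widetilde Y\circ U}$. This vanishes unless $i=j$. For $i=j$, the functions $U\mapsto\ip Y{\widetilde Y\circ U}$ are the matrix entries of the representation ${\cal H}_j$. By Schur orthogonality they are pairwise orthogonal, also across different $j$, and have squared norm $1/d_j$.
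\end{proof}

\begin{lemma}\label{lem:oneway}
Let $1\le k\le\sqrt n/10$ be an integer. If $0\le h\le e^k$ and $\E_\sigma h=1$, then $\E_\mu T_1h=1$ and $\E_\mu(T_1h-1)^2=O(k^2/n)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:expand}, the mean is $1$ and the variance is $\sum_{j\ge1}\|h_j\|_2^2/d_j$.

View $h_j$ as a polynomial on $\R^n\times\R^n$ that is homogeneous of degree $j$ in each argument. At a standard Gaussian point, its value is the product of two independent factors. One is $h_j$ at the pair of directions. The other is radial, and its $L^q$ norm is at least its $L^2$ norm for $q\ge2$. Hence Fact \ref{fact:hyper} gives $\|h_j\|_q\le(q-1)^j\|h_j\|_2$ with respect to $\sigma$. By H\"older's inequality,
\[\|h_j\|_2^2=\ip h{h_j}\le\|h\|_{q/(q-1)}\|h_j\|_q\le e^{k/q}(q-1)^j\|h_j\|_2.\]
For $1\le j\le k$, take $q=2k/j$. This gives
\[\frac{\|h_j\|_2^2}{d_j}\le\left(\frac{4ek^2}{j^2}\cdot\frac{2j}n\right)^j\le\left(\frac{8ek^2}n\right)^j,\]
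and these terms sum to $O(k^2/n)$. The terms with $j>k$ sum to at most $\|h\|_2^2/d_k\le(2ek/n)^k=O(k/n)$.
\end{proof}

The same expansion shows that acceptance curves are regular.

\begin{lemma}\label{lem:regular}
Let $p$ be the curve of a $k$-bit protocol in dimension $n$, where $8\le k\le\sqrt n/10$.
\begin{enumerate}
\item $|p(c)-p(c')|\le2k^2|c-c'|+2/n$ for all $c,c'\in[-1,1]$.
\item If $c\in[-1,1]$ is random, with mean $\eta\in[-0.8,0.8]$, then $|\E\,p(c)-p(\eta)|=O(k^2\Var(c)+1/n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $D_c(A\times B)=\ip{\one_B}{T_c\one_A}$. Dropping the terms $j>k$ in Lemma \ref{lem:expand} leaves a polynomial in $c$ of degree at most $k$, and changes the value by at most $d_k^{-1/2}\le n^{-k/4}$. Sum over the accepting rectangles and average over the coins. We obtain a polynomial $Y$ of degree at most $k$ with
\[|Y-p|\le2^kn^{-k/4}\le n^{-k/8}\le1/n\]
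on $[-1,1]$, where we used $n\ge6400$. In particular $|Y|\le2$ there, and the first part follows from Fact \ref{fact:markov}.

For the second part, we claim that
\[|Y(c)-Y(\eta)-Y'(\eta)(c-\eta)|=O(k^2)\cdot(c-\eta)^2\qquad\mbox{for all }c\in[-1,1].\]
For $|c|\le0.9$ this is Taylor's theorem. Otherwise $|c-\eta|\ge0.1$, and the left side is $O(k)$. Now take expectations.
\end{proof}

\section{Large rectangles under opposite correlations}
\label{sec:rectangle}

From now on, $k$ is an integer with $k\ge8+\ln n$. Theorem \ref{thm:rectangle}, Proposition \ref{prop:second} and Theorem \ref{thm:flat} hold trivially, with suitable implied constants, if $k>\sqrt n/100$ or if $n$ is bounded. In their proofs we therefore assume that $k\le\sqrt n/100$ and that $n$ is large.

\subsection{Signal and noise}

Define $P_+$ and $P_-$ as follows. Draw $U\sim\mu$ and independent standard Gaussian vectors $w\in\R^n$ and $\xi\in\R^{2n}$. We call
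\[\ell_\pm=\sqrt2\,(w,\pm Uw)\in\R^{2n}\]
the {\em signal}, and $\xi$ the {\em noise}. Bob receives $U$. Alice receives the two halves of $\ell_\pm+\xi$, each scaled to unit length. Given $U$, the vector $\ell_\pm+\xi$ is a centered Gaussian with covariance
\[3I\pm2R_U,\qquad\mbox{where}\quad R_U=\begin{pmatrix}0&U^T\\U&0\end{pmatrix}.\]

Given $U$, the law of $(x,U^Tz)$ is rotation invariant and does not depend on $U$. So $P_\pm$ is the mixture of the distributions $D_{\pm c_1}$, where $c_1$ is the cosine of the angle between $\sqrt2w+\xi_1$ and $\sqrt2w+\xi_2$, and $\xi_1,\xi_2$ are the halves of $\xi$. In particular, Alice's input has law $\sigma$.

The next lemma describes what a small change in the covariance of the noise does to an event.

\begin{lemma}\label{lem:noise}
Let $\xi\sim N(0,I)$, and let $E$ be a set with $\Pr[\xi\in E]\ge e^{-2k}$. Put $\Psi=\E[\xi\xi^T\mid\xi\in E]-I$. Then $\|\Psi\|_F\le8k$. Moreover, for every symmetric $\Delta$ with $\Tr\Delta=0$ and $\|\Delta\|_F\le1/2$,
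\[\Pr[N(0,I+\Delta)\in E]\ \ge\ \Pr[\xi\in E]\cdot\exp\left(\tfrac12\ip\Delta\Psi-9k\|\Delta\|_F^2\right).\]
\end{lemma}

\begin{proof}
Let $M$ be symmetric with $\|M\|_F=1$. The quadratic $Y=\xi^TM\xi-\Tr M$ has $\|Y\|_2=\sqrt2$. By H\"older's inequality and Fact \ref{fact:hyper},
\[\ip M\Psi=\E[Y\mid\xi\in E]\le\|Y\|_{2k}\cdot\Pr[\xi\in E]^{-1/(2k)}\le2\sqrt2\,ek\le8k.\]
This proves the first claim.

For $|\lambda|\le1/2$ we have $1-(1+\lambda)^{-1}\ge\lambda-2\lambda^2$ and $\ln(1+\lambda)\le\lambda$. Apply these to the eigenvalues of $\Delta$. Since $\Tr\Delta=0$, the density of $N(0,I+\Delta)$ relative to $N(0,I)$ is
\[\exp\left(\tfrac12\xi^T\big(I-(I+\Delta)^{-1}\big)\xi-\tfrac12\ln\det(I+\Delta)\right)\ \ge\ \exp\left(\tfrac12\xi^T\Delta\xi-\xi^T\Delta^2\xi\right).\]
Conditioned on $\xi\in E$, the last exponent has mean
\[\tfrac12\ip\Delta\Psi-\ip{\Delta^2}{I+\Psi}\ \ge\ \tfrac12\ip\Delta\Psi-(1+8k)\|\Delta\|_F^2.\]
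Jensen's inequality gives the second claim.
\end{proof}

\subsection{The rectangle inequality}

\begin{theorem}\label{thm:rectangle}
If $A\subseteq S\times S$ and $B\subseteq\SO(n)$ satisfy $\sigma(A)\ge e^{-k}$ and $\mu(B)\ge e^{-k}$, then
\[\frac{P_+(A\times B)+P_-(A\times B)}2\ \ge\ \left(1-O(k^2/n)\right)\sigma(A)\mu(B).\]
\end{theorem}

\begin{proof}
Write $Z_\pm=P_\pm(A\times B)/(\sigma(A)\mu(B))$. Let $\widehat A\subseteq\R^{2n}$ be the set of vectors whose normalized halves form a pair in $A$. For $\ell\in\R^{2n}$, let $f(\ell)=\Pr[\ell+\xi\in\widehat A]$. If $f(\ell)\ge e^{-2k}$, define
\[g(\ell)=f(\ell)/\sigma(A),\qquad\Psi(\ell)=\E[\xi\xi^T\mid\ell+\xi\in\widehat A]-I.\]
Otherwise set $g(\ell)=0$ and $\Psi(\ell)=0$. These functions are defined in terms of $A$ alone. For Haar-random $U$ we have $\E f(\ell_\pm)=\sigma(A)$. Together with Lemma \ref{lem:noise}, this gives
\begin{equation}\label{eq:g}
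0\le g\le e^k,\qquad\E\,g(\ell_\pm)\ge1-e^{-k},\qquad\|\Psi\|_F\le8k.
\end{equation}

\medskip\noindent{\em Step 1: moving Bob's set into the noise.}
Let $(U,U')$ be the coupling from Fact \ref{fact:transport}, independent of $w$. Put $\Delta=2(R_{U'}-R_U)$. This matrix is symmetric and traceless, and $\E\|\Delta\|_F^2=O(k/n)$. By definition,
\[Z_\pm=\frac1{\sigma(A)}\,\E_{U'}\Pr\big[N(0,3I\pm2R_{U'})\in\widehat A\big].\]
From here on, $\ell_\pm$ is the signal formed with the Haar-random matrix $U$. Given $(U,U')$, it has covariance $2I\pm2R_U$. If $\|\Delta\|_F\le1/2$, then adding independent noise $N(0,I\pm\Delta)$ to it produces exactly $N(0,3I\pm2R_{U'})$. Applying Lemma \ref{lem:noise} to the set $\widehat A-\ell_\pm$ and the matrix $\pm\Delta$, we get
\begin{equation}\label{eq:step1}
Z_\pm\ \ge\ \E_{U,U',w}\left[\one_{\|\Delta\|_F\le1/2}\cdot g(\ell_\pm)\exp\left(\pm\tfrac12\ip\Delta{\Psi(\ell_\pm)}-9k\|\Delta\|_F^2\right)\right].
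\end{equation}

\medskip\noindent{\em Step 2: separating $\Delta$ from the signal.}
Put $\psi(\ell)=\Psi(\ell)/(8\sqrt k)$ and $v=4\sqrt k\,\Delta$. Then
\[\|\psi\|_F^2\le k,\qquad\ip v\psi=\tfrac12\ip\Delta\Psi,\qquad\tfrac12\|v\|_F^2=8k\|\Delta\|_F^2.\]
Let $\Gamma$ be a $2n\times2n$ matrix of independent standard Gaussians, independent of everything else. Let
\[\kappa_\Gamma(\ell)=\exp\left(\ip\Gamma{\psi(\ell)}-\tfrac12\|\psi(\ell)\|_F^2\right)\]
be the density of $N(\psi(\ell),I)$ relative to the law of $\Gamma$. Then
\begin{equation}\label{eq:mgf}
\E_\Gamma\left[\kappa_\Gamma(\ell)\,e^{\pm\ip\Gamma v}\right]=\exp\left(\pm\tfrac12\ip\Delta{\Psi(\ell)}+8k\|\Delta\|_F^2\right).
\end{equation}
Define
\[h_\Gamma(\ell)=g(\ell)\,\kappa_\Gamma(\ell)\,\one_{\kappa_\Gamma(\ell)\le e^{2k}},\qquad
F^\pm_\Gamma(U)=\E_w\,h_\Gamma(\ell_\pm),\qquad
\omega=\one_{\|\Delta\|_F\le1/2}\cdot e^{-17k\|\Delta\|_F^2}.\]
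Substituting (\ref{eq:mgf}) into (\ref{eq:step1}), and using $g\kappa_\Gamma\ge h_\Gamma$, gives
\[Z_\pm\ \ge\ \E_{\Gamma,U,U'}\left[\omega\,e^{\pm\ip\Gamma v}F^\pm_\Gamma(U)\right].\]
The two expectations are over the same random triple $(\Gamma,U,U')$. We add them and apply the arithmetic-geometric mean inequality pointwise. The exponentials cancel, leaving
\begin{equation}\label{eq:step2}
\frac{Z_++Z_-}2\ \ge\ \E_{\Gamma,U,U'}\left[\omega\sqrt{F^+_\Gamma(U)F^-_\Gamma(U)}\right].
\end{equation}
Note that $0\le\omega\le1$, and that $1-\omega\le17k\|\Delta\|_F^2$, also when $\|\Delta\|_F>1/2$. Hence $\E[1-\omega]=O(k^2/n)$.

\medskip\noindent{\em Step 3: fixing $\Gamma$.}
For $(x,z)\in S\times S$, let $\bar h_\Gamma(x,z)=\E_r\,h_\Gamma(rx,rz)$, where $r$ is distributed as $\sqrt2|w|$. Let $m_\Gamma=\E_\sigma\bar h_\Gamma$. The length and direction of $w$ are independent, so
\[F^\pm_\Gamma(U)=\E_x\,\bar h_\Gamma(x,\pm Ux).\]
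Fix $\Gamma$ with $m_\Gamma\ge e^{-k}$. Since $h_\Gamma\le e^{3k}$, the two functions $\bar h_\Gamma(x,\pm z)/m_\Gamma$ have mean $1$ and are bounded by $e^{4k}$. As $U$ is Haar-random, Lemma \ref{lem:oneway} with parameter $4k$ shows that $X_\pm=F^\pm_\Gamma(U)/m_\Gamma$ satisfies
\[\E X_\pm=1,\qquad\E(X_\pm-1)^2=O(k^2/n).\]
We use two pointwise inequalities. Since $|\sqrt X-1|\le|X-1|$ for $X\ge0$,
\[\sqrt{X_+X_-}=\frac{X_++X_-}2-\frac{(\sqrt{X_+}-\sqrt{X_-})^2}2\ \ge\ \frac{X_++X_-}2-(X_+-1)^2-(X_--1)^2.\]
Also,
\[\omega X_\pm=X_\pm-(1-\omega)-(1-\omega)(X_\pm-1)\ \ge\ X_\pm-\tfrac32(1-\omega)-\tfrac12(X_\pm-1)^2.\]
Multiply the first by $\omega$, substitute the second, and take expectations. We obtain
\begin{equation}\label{eq:step3}
\E_{U,U'}\left[\omega\sqrt{F^+_\Gamma(U)F^-_\Gamma(U)}\right]\ \ge\ \left(1-O(k^2/n)\right)m_\Gamma.
\end{equation}

\medskip\noindent{\em Step 4: averaging over $\Gamma$.}
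When $\Gamma$ is drawn from $N(\psi(\ell),I)$, the variable $\ln\kappa_\Gamma(\ell)$ is Gaussian, with mean at most $k/2$ and variance at most $k$. It exceeds $2k$ with probability at most $e^{-9k/8}$. Hence $\E_\Gamma h_\Gamma(\ell)\ge(1-e^{-k})g(\ell)$ for every $\ell$. Since $m_\Gamma=\E_{U,w}h_\Gamma(\ell_+)$, (\ref{eq:g}) gives $\E\,m_\Gamma\ge1-2e^{-k}$. The values of $\Gamma$ with $m_\Gamma<e^{-k}$ contribute at most $e^{-k}$ to this mean. So (\ref{eq:step2}) and (\ref{eq:step3}) yield
\[\frac{Z_++Z_-}2\ \ge\ 1-3e^{-k}-O(k^2/n).\]
This proves the theorem, because $e^{-k}\le1/n$.
\end{proof}

\subsection{From rectangles to curves}

Let $\eta=\E\,c_1$. The squared lengths and the inner product of $\sqrt2w+\xi_1$ and $\sqrt2w+\xi_2$, divided by $n$, have means $3,3,2$ and variances $O(1/n)$. The cosine is a bounded function of these three quantities, and it is Lipschitz near $(3,3,2)$. So $\E(c_1-2/3)^2=O(1/n)$. In particular $\Var(c_1)=O(1/n)$, and $0.5\le\eta\le0.8$ for large $n$.

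\begin{proposition}\label{prop:second}
The curve $p$ of any $k$-bit protocol in dimension $n$ satisfies
\[|p(\eta)+p(-\eta)-2p(0)|=O(k^2/n).\]
\end{proposition}

\begin{proof}
Let $P=(P_++P_-)/2$ and $Q=\sigma\times\mu$. Fix the coins. The rectangles with $Q$-measure below $e^{-2k}$ have total $Q$-measure at most $2^ke^{-2k}\le1/n$. Theorem \ref{thm:rectangle}, with parameter $2k$, applies to all the others. Summing over accepting rectangles gives $P(\mbox{accept})\ge Q(\mbox{accept})-O(k^2/n)$. Summing over rejecting rectangles gives the same inequality for rejection. After averaging over the coins,
\[|P(\mbox{accept})-Q(\mbox{accept})|=O(k^2/n).\]
Now $P_\pm(\mbox{accept})=\E\,p(\pm c_1)$. Likewise $Q(\mbox{accept})=\E\,p(c_0)$, where $c_0$ is the inner product of two independent random unit vectors, which has mean $0$ and variance $1/n$. By Lemma \ref{lem:regular}, these three expectations are within $O(k^2/n)$ of $p(\eta)$, $p(-\eta)$ and $p(0)$.
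\end{proof}

\section{Putting the pieces together}

\begin{theorem}\label{thm:flat}
Let $p$ be the curve of a $k$-bit protocol in even dimension $n$. For every integer $L\ge1$,
\[\left|p\big(\pm(1-2^{-L})\big)-p(0)\right|=O\left(\frac k{\sqrt n}+\frac{Lk^2}n\right).\]
Moreover,
\[|p(\pm1)-p(0)|=O\left(\frac k{\sqrt n}+\frac{k^2\log n}n\right).\]
\end{theorem}

\begin{proof}
Let $\eta\ge1/2$ be the constant for dimension $n/2$. Suppose $0\le a\le(1-|t|)/2$, and put $b=a/\eta$, so that $|t|+b\le1$. By Lemma \ref{lem:closure}, $p(t+bc)$ is the curve of a $k$-bit protocol in dimension $n/2$. Proposition \ref{prop:second} then gives
\begin{equation}\label{eq:diff}
|p(t+a)+p(t-a)-2p(t)|\le\eps,
\end{equation}
where $\eps=O(k^2/n)$ does not depend on $t$ or $a$. After enlarging $\eps$ by a constant factor, (\ref{eq:diff}) also holds for $p^2$, which is the curve of a $2k$-bit protocol.

Use both versions with $t=0$ and $a=1/2$. The identity
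\[\sum_\pm\big(p(\pm\tfrac12)-p(0)\big)^2=\big[p(\tfrac12)^2+p(-\tfrac12)^2-2p(0)^2\big]-2p(0)\big[p(\tfrac12)+p(-\tfrac12)-2p(0)\big]\]
shows that $|p(\pm\frac12)-p(0)|\le\sqrt{3\eps}$.

We treat the positive sign; the other is symmetric. Write $r(s)=p(1-s)$. For $0<s\le1/2$, (\ref{eq:diff}) gives
\[|r(s/2)+r(3s/2)-2r(s)|\le\eps,\qquad|r(s)+r(2s)-2r(3s/2)|\le\eps.\]
Adding twice the first expression to the second eliminates $r(3s/2)$:
\[\left|2\big(r(s/2)-r(s)\big)-\big(r(s)-r(2s)\big)\right|\le3\eps.\]
So the increments $\delta_i=r(2^{-i-1})-r(2^{-i})$ satisfy $|\delta_0|\le\sqrt{3\eps}$, and $|\delta_i|\le|\delta_{i-1}|/2+3\eps/2$ for $i\ge1$. By induction, $|\delta_i|\le2^{-i}\sqrt{3\eps}+3\eps$. Summing over $0\le i<L$,
\[|p(1-2^{-L})-p(0)|\le2\sqrt{3\eps}+3L\eps.\]
This is the first claim. For the second, take $L=\lceil\log_2n\rceil$. By Lemma \ref{lem:regular}, $|p(1)-p(1-2^{-L})|=O(k^2/n)$.
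\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose an even $n$ with $2n\in\{N,N-2\}$. Given $(x,z,U)$ in dimension $n$, Alice forms $u=(x,z)/\sqrt2$, and Bob forms the graph $H=\{(w,Uw):w\in\R^n\}$. If $2n=N-2$, they append two coordinates on which $u$ is zero, and Bob adds one of the two new directions to $H$. The reflection in the graph of $U$ is $R_U$, and $\ip u{R_Uu}=\ip z{Ux}$. So under $D_c$,
\[\mathrm{dist}(u,H)^2=\frac{1-c}2,\qquad\mathrm{dist}(u,H^\perp)^2=\frac{1+c}2.\]
Consider a protocol for $\VSP_\vartheta$, and let $k$ be the larger of its cost and $\lceil8+\ln n\rceil$. The resulting curve satisfies $p(c)-p(-c)\ge1/3$ whenever $c\ge1-2\vartheta^2$.

Taking $c=1$ in Theorem \ref{thm:flat} gives $k=\Omega(\sqrt{n/\log n})$. In particular, for large $n$ the number $k$ is the actual cost. If $\vartheta>0$, we may also take $c=1-2^{-L}$ with $L=\lceil\log_2(1/\vartheta^2)\rceil$, which gives $k=\Omega(\sqrt{n/L})$. The matching upper bound for fixed $\vartheta$ is recalled in Appendix \ref{app:upper}.
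\end{proof}

The bound also covers the sign distribution of \cite{FU10}, with $x$ drawn from the sphere in place of the cube. Suppose Bob holds a Haar-random $U$, and Alice holds either $(x,\sgn(Ux))$ or $x$ together with independent random signs. She can produce these inputs from $D_1$ and $\sigma\times\mu$ by taking the signs of $z$. By Lemma \ref{lem:regular}, the acceptance probability under $\sigma\times\mu$ is $p(0)\pm O(k^2/n)$. So distinguishing the two cases with constant advantage takes $\Omega(\sqrt{n/\log n})$ bits.

\section{The exact promise: discussion}

We expect that $\VSP_0$ also needs $\Omega(\sqrt N)$ bits, but we have not proved this. The factor $\sqrt{\log N}$ comes only from the hybrid argument in Theorem \ref{thm:flat}, which charges the protocol's entire communication to each of $\log n$ scales. To remove it, one could try to show that the information in a transcript must be divided among the scales.

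We also do not prove the sampling conjecture of \cite{KR11}. It concerns the exact sections of a set by $H$ and $H^\perp$, whereas Theorem \ref{thm:rectangle} concerns noisy ones. Our passage to the exact problem uses the fact that an acceptance curve is bounded, and so it applies to protocols and not to single rectangles.

Finally, the randomness of the unitary matters in our proof. Fact \ref{fact:transport} lets us move Bob's matrix by only $O(\sqrt{k/n})$, and this is why the noise can absorb the move. The proof does not apply to explicit or sparse families of unitaries such as those constructed in \cite{FU10}.

\appendix
\section{The matching upper bound}
\label{app:upper}

The following protocol is due to Raz \cite{Raz99}; we give a short analysis. The players share $2^k$ independent standard Gaussian vectors in $\R^N$. Alice sends the index of the vector $\gamma$ that has the largest inner product $a$ with $u$. Bob announces the sign of $\ip\gamma{R\gamma}$, where $R$ is the reflection in $H$.

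Let $t=\ip u{Ru}$. The promise says that $|t|\ge1-2\vartheta^2$, and the correct answer is the sign of $t$. Write $\gamma=au+\gamma'$, where $\gamma'$ is a standard Gaussian in $u^\perp$, independent of $a$. Then
\[\ip\gamma{R\gamma}=a^2t+2a\ip{Ru}{\gamma'}+\ip{\gamma'}{R\gamma'}.\]
Given $a$, this has mean $(a^2-1)t$, because $\Tr R=0$, and variance at most $4a^2+2N$. The maximum of $2^k$ standard Gaussians exceeds $\sqrt k$ with probability $1-o(1)$. In that case, by Chebyshev's inequality, Bob errs with probability $O\big((1/k+N/k^2)/t^2\big)$. So it suffices to take $k=C\sqrt N/(1-2\vartheta^2)^2$ for a large constant $C$.

\end{document}
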